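# Gaussian Process Regression in Truly Subquadratic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a truly subquadratic algorithm for Gaussian process regression (kernel ridge regression) on arbitrary high-dimensional data. Take $n$ training and $n$ test points in dimension $n^{o(1)}$, labels in $[-1,1]$, and constant noise variance. In time $O(n^{1.626})$ we compute every posterior mean and variance to any additive error $n^{-o(1)}$. Nothing is assumed about the spectrum, sparsity or diameter of the data. The same method improves the $n/\varepsilon$ bound for batch kernel density estimation to $n/\varepsilon^{0.77}$. The main tool is a sketch of width $R$ whose error is about $1/R$ rather than $1/\sqrt R$.

## 1. Introduction

We are given $n$ training points $x_i\in\mathbb R^d$, labels $y\in\mathbb R^n$, up to $n$ test points, and a noise variance $0<\lambda\le n$. For a kernel $k$, put $K=(k(x_i,x_j))_{ij}$, $A=K+\lambda I$ and $k_z=(k(z,x_i))_i$. The posterior mean and variance at $z$ are
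$$\mu(z)=k_z^\top A^{-1}y,\qquad \sigma^2(z)=k(z,z)-k_z^\top A^{-1}k_z .$$
The vector $\alpha^*=A^{-1}y$ minimizes the ridge objective $J(\alpha)=\|K\alpha-y\|^2+\lambda\,\alpha^\top K\alpha$.

Our main case is the Gaussian kernel, with any bandwidth. More generally we allow
$$k(x,x')=\int_0^\infty e^{-a\|x-x'\|^2}\,d\nu(a),\qquad \nu\text{ a probability measure}. \tag{1}$$
By Schoenberg's theorem [Sch38], these are exactly the normalized continuous radial kernels that are positive semidefinite (PSD) in every dimension. They include the exponential, Matérn and rational quadratic kernels.

Writing down $K$ takes $n^2$ time. The problem we settle is whether regression to moderate accuracy can be done in time $n^{2-\Omega(1)}$ on every input.

### Previous results

**Regression.** Let $d_\lambda=\operatorname{tr}(KA^{-1})$ be the effective dimension. Nyström sampling uses $\tilde O(nd_\lambda)$ kernel evaluations and $\tilde O(nd_\lambda^2)$ time [MM17]. Random-feature and sketching methods [AKM+17, AKK+20, WZ20] form at least about $d_\lambda$ features per point. Multilevel preconditioning takes time $\tilde O(n^2+d_\lambda^\omega)$ [DMY25].

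For $\lambda=1$ one can have $d_\lambda=\Theta(n)$, and then all these bounds are at least quadratic. Fernández, Woodruff and Yasuda [FWY19] show that reading $\Omega(nd_\lambda)$ entries of $K$ is necessary to approximate $\alpha^*$. Fast Gauss transforms avoid reading entries, but are exponential in $d$.

Backurs, Indyk and Schmidt [BIS17] prove conditional quadratic hardness, but only for $\lambda=0$ and error $\exp(-\omega(\log^2n))$. To my knowledge, neither a subquadratic algorithm nor a hardness result was known for constant $\lambda$ and constant error.

**Kernel sums.** For $n$ kernel density queries with additive error $\varepsilon$, the best general bound in high dimension is $\tilde O(n/\varepsilon)$. It comes from discrepancy coresets, whose size is optimal [PT20, KL19; see also CKW24]. Alman and Guan [AG24] raise the question of whether this running time is optimal.

For signed vectors $v$, Indyk, Kapralov, Sheth and Wagner [IKSW25] approximate $Kv$ to Euclidean error $\varepsilon\|v\|_2$ in time $\tilde O(dn^{1.89}/\varepsilon^2)$. They need a sparsity assumption, which forces the entries of $K$ to sum to $O(n)$.

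### New results

Let $\omega(h,1,1)$ be the exponent for multiplying an $R^h\times R$ matrix by an $R\times R$ matrix. Fix constants $h\ge1$ and $\beta>\omega(h,1,1)-h$; necessarily $\beta>1$. Define
$$\mathcal C(R)=(n+R^h)R^\beta .$$
The exponent is symmetric in its three arguments. So by blocking, a matrix product with dimensions $O(n),R,R$, in any order, costs $O(\mathcal C(R))$. We may take:

- $(h,\beta)=(2,\,1.2502)$ or $(1,\,1.372)$, since $\omega(2,1,1)\le3.2501$ and $\omega<2.372$ [ADV+25];
- $(h,\beta)=(1,\,1.2501)$, since $\omega\le9/4$ [Ope26];
- $\beta$ arbitrarily close to $1$, for $h$ large enough [LR83].

Throughout, $\tilde O$ hides factors polynomial in $d$ and $\log(n+1/\lambda+1/\varepsilon)$.

**Theorem 1 (regression).** Let $0<\varepsilon\le1$. In time $\tilde O\big(\mathcal C(\sqrt{n/\lambda}/\varepsilon)\big)$ one can compute:

(a) numbers $\hat\mu(z)$ such that, with probability at least $1-n^{-10}$, every training and test point $z$ satisfies
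$$|\hat\mu(z)-\mu(z)|\le\varepsilon\|y\|_2/\sqrt n;$$

(b) a vector $\hat\alpha$ with $J(\hat\alpha)\le(1+\varepsilon^2)\min J$, with probability at least $0.9$.

For $\lambda\varepsilon^2\ge1/n$ the time is $\tilde O\big(n\,(n/\lambda\varepsilon^2)^{0.626}\big)$. This is truly subquadratic whenever $d=n^{o(1)}$ and $\lambda\varepsilon^2\ge n^{-0.59}$.

**Theorem 2 (kernel sums).** Let $v\in\mathbb R^n$ and $0<\varepsilon\le 1$. In time $\tilde O\big(\mathcal C(\varepsilon^{-2/(\beta+2)})\big)$ one can approximate $k_z^\top v$ to error $\varepsilon\|v\|_1$ at all training and test points, with probability at least $1-n^{-10}$. In particular:

(a) time $\tilde O(n\varepsilon^{-0.77})$ always suffices;

(b) for every $\xi>0$ there is $c>0$ such that time $\tilde O(n\varepsilon^{-2/3-\xi})$ suffices when $\varepsilon\ge n^{-c}$;

(c) Euclidean error $\varepsilon\|v\|_2$ is achievable in time $\tilde O(n^{1.77}\varepsilon^{-0.77})$.

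So the $n/\varepsilon$ bound is not optimal for any kernel of the form (1). Part (c) removes the assumption of [IKSW25] and improves its exponents of $n$ and $1/\varepsilon$.

**Corollary 3 (full inference).** Suppose $d,\lambda,1/\lambda,1/\varepsilon\le n^{o(1)}$ and $\|y\|_2^2\le n$. In time $O(n^{1.626})$ one can compute, with probability at least $0.9$, all posterior means and variances to error $\varepsilon$ and the log marginal likelihood to error $\varepsilon n$.

The true exponent in Corollary 3 is arbitrarily close to $\omega(2,1,1)/2$, so newer rectangular bounds such as [Uzn26] can be substituted directly. The figure $1.626$ does not depend on [Ope26]. Without [Ope26], the figure $0.77$ becomes $0.814$.

**Model.** We count operations on a real RAM with elementary functions. For a non-Gaussian kernel (1), we assume known bounds $u_0\le u_1$ on the nonzero squared distances. We also take a short quadrature rule for $\nu$ (Lemma 4) as part of the kernel's description, and all times gain a factor $\operatorname{polylog}(u_1/u_0)$. The Gaussian kernel needs none of this.

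### Method and credit

We use iterative refinement, following Alman, Chu, Schild and Song [ACSS20], who do linear algebra on geometric graphs without forming the matrix. In their scheme, a low-degree approximation of the kernel gives a low-rank multiplier, and a random projection gives a crude approximation of the matrix. Iterative refinement then combines the two into a solver. Their multiplier needs the whole kernel to have low degree, and they do not consider regression.

We apply low-rank expansions one factor at a time. The Gaussian kernel is nearly a product of few low-degree factors. If we project after absorbing each factor, then the *error* of each projection step has low rank and can be computed exactly. Adding these errors back squares the relative error. This corrected sketch (Lemma 5) is the new step. Our reduction to Gaussians (Lemma 4) resembles their device of simulating one kernel by rescalings of another, which they used for hardness.

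The other ingredients are known:

- Sketching a tensor product factor by factor appears in [AKK+20].
- Formula (3) below has the same shape as the tangent-space projector for tensor trains [LOV15].
- Splitting features into two halves to exploit fast matrix multiplication appears in [NZ04, Val12].
- The solver combines recursive preconditioning [ST04], accelerated proximal steps [FGKS15] and inexact Chebyshev analysis [GO88].

**Notation.** Write $\|u\|_B=\sqrt{u^\top Bu}$, and write $\circ$ for the entrywise product. For a random vector $X$ let $[X]_B=(\mathbb E\|X\|_B^2)^{1/2}$, and for a random scalar let $[X]=(\mathbb EX^2)^{1/2}$. These satisfy the triangle inequality. Every subroutine call uses fresh randomness, so its guarantee holds conditionally on the past.

## 2. Factoring the kernel matrix

A *product matrix* is an $N\times N$ matrix $K_1\circ\dots\circ K_T$, where $K_t$ is the Gram matrix of given vectors $\phi_t(1),\dots,\phi_t(N)\in\mathbb R^D$ of norm at most $1$. A *structured matrix* is a convex combination of $\tilde O(1)$ product matrices with $T,D=\tilde O(1)$. It is PSD, its entries lie in $[-1,1]$, and its principal submatrices are structured.

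**Lemma 4.** Take $2\le N\le 2n$ points and $0<\eta<1/2$ with $\log(1/\eta)=\tilde O(1)$. In time $\tilde O(N)$ one can construct the factors of a structured matrix that is entrywise within $\eta$ of their kernel matrix.

*Proof.* We first treat the Gaussian kernel, rescaled to $e^{-\|x-x'\|^2}$. Let $H=1+\lceil2\log_2N\rceil$. Define $r\ge1$ by $\gamma:=e^{-r^2}=\eta/(d(H+4))$.

*One factor.* Poisson summation gives
$$\sum_{m\in\mathbb Z}e^{-(x+4rm)^2}=\sum_{j\in\mathbb Z}c_j\cos\frac{\pi jx}{2r},\qquad c_j=\frac{\sqrt\pi}{4r}\,e^{-(\pi j/4r)^2}.$$
For $|x|\le2r$, the terms with $m\ne0$ total at most $2\sum_{m\ge1}e^{-4r^2m^2}\le3\gamma^4$. With $M=\lceil3r^2\rceil$, we have $\sum_{|j|>M}c_j\le\operatorname{erfc}(\pi M/4r)\le\gamma^4$.

Let $p(x)$ be the sum over $|j|\le M$, divided by $1+4\gamma^4$. Then $p(0)\le1$, and
$$|p(x)-e^{-x^2}|\le8\gamma^4\le\gamma\qquad\text{for }|x|\le2r.$$
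The coefficients of $p$ are positive. By the cosine subtraction formula, $p(x-x')=\langle\phi(x),\phi(x')\rangle$ for an explicit $\phi(x)\in\mathbb R^{2M+1}$ of norm at most $1$. In particular $|p|\le1$ everywhere.

*One coordinate.* Sort the $N$ values of this coordinate, and shrink every gap longer than $r$ to length $r$. A distance that changes is at least $r$ both before and after, so each one-dimensional kernel value changes by at most $\gamma$. All differences $x$ now satisfy $|x|\le Nr$.

Put $a_j=2^{-j}$ for $1\le j<H$ and $a_H=2^{-(H-1)}$. Then $\sum_ja_j=1$ and $\sqrt{a_H}\,|x|\le r$. We claim
$$\Big|\prod_{j=1}^Hp(\sqrt{a_j}\,x)-e^{-x^2}\Big|\le(H+3)\gamma .$$
If $\sqrt{a_1}|x|\le2r$, the $j$th factor is within $\gamma$ of $e^{-a_jx^2}$ for every $j$, which gives the claim. Otherwise, the first $j$ with $\sqrt{a_j}|x|\le2r$ also has $\sqrt{a_j}|x|>r$. That factor has absolute value at most $2\gamma$, and $e^{-x^2}\le\gamma$, so the claim holds again.

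Multiplying over the $d$ coordinates gives a product matrix with $T=dH$, $D=2M+1$ and error at most $d(H+4)\gamma=\eta$.

*General kernels.* Clamp $a$ in (1) to the interval $[\eta/u_1,\ \ln(1/\eta)/u_0]$. For $u\in\{0\}\cup[u_0,u_1]$ this changes $e^{-au}$ by at most $\eta$. Split the interval into dyadic pieces $[b,2b]$. On such a piece,
$$e^{-au}=\sum_{j\ge0}e^{-2bu}\frac{(2bu)^j}{j!}\Big(1-\frac a{2b}\Big)^j,$$
and the terms with $j\ge q:=\lceil\log_2(1/\eta)\rceil$ total at most $\eta$.

By Carathéodory's theorem, the measure on each piece can be replaced by at most $q$ nonnegative atoms in that piece with the same moments of order below $q$. This is the quadrature rule. It depends only on $\nu,\eta,u_0,u_1$, and it expresses $k$ as a convex combination of $\tilde O(1)$ Gaussians up to error $3\eta$. Apply the Gaussian case to each one, and rescale $\eta$. ∎

## 3. A sketch with error $1/R$

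**Lemma 5.** Let $K$ be structured of order $N\le2n$, and let $0<\delta\le1$. There is a randomized procedure $\mathrm{MV}_\delta$, running in time $\tilde O(\mathcal C(1/\delta))$, such that for all fixed $u,v$,
$$\big[u^\top(\mathrm{MV}_\delta(v)-Kv)\big]\le\delta\,\|u\|_K\|v\|_K. \tag{2}$$

*Proof.* It suffices to treat a product matrix. Indeed, if $K=\sum_j w_jK^{(j)}$, we combine the outputs linearly and use $\sum_jw_j\|u\|_{K^{(j)}}\|v\|_{K^{(j)}}\le\|u\|_K\|v\|_K$.

**Construction.** Let $R=\lceil3T/\delta\rceil$. Let $S_1,\dots,S_T,S_1',\dots,S_T'$ be $R\times RD$ matrices with independent uniform entries $\pm1/\sqrt R$. Starting from $\ell_0(i)=g_{T+1}(i)=e_1\in\mathbb R^R$, define left and right sketches
$$\ell_t(i)=S_t\big(\ell_{t-1}(i)\otimes\phi_t(i)\big),\qquad g_t(i)=S'_t\big(\phi_t(i)\otimes g_{t+1}(i)\big).$$
Let $L_t$ and $G_t$ be their Gram matrices, so that $L_0$ and $G_{T+1}$ are all-ones. The errors of the individual steps are
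$$E_s=L_{s-1}\circ K_s-L_s,\qquad F_t=K_t\circ G_{t+1}-G_t .$$
The procedure returns $\tilde Kv$, where
$$\tilde K=L_T+\sum_{s=1}^TE_s\circ G_{s+1}. \tag{3}$$

**Time.** Computing $\ell_t$ or $g_t$ for all points is one $N\times RD\times R$ matrix product. The matrix $\tilde K$ is a signed sum of $2T+1$ matrices of the form $(PP^\top)\circ(QQ^\top)$, where $P$ has at most $RD$ columns and $Q$ has $R$ columns. For each of them,
$$\big((PP^\top)\circ(QQ^\top)\big)v=\operatorname{diag}(PMQ^\top),\qquad M=P^\top\operatorname{diag}(v)\,Q .$$
We compute $M$, then $PM$, then $N$ inner products of length $R$. The total cost is $O(TD\,\mathcal C(R))=\tilde O(\mathcal C(1/\delta))$.

**The error identity.** Let $K_{(s,t)}$ be the entrywise product of the $K_j$ with $s<j<t$, which is all-ones if there are none. Telescoping $L_s\circ K_{(s,T+1)}$ over $s$, and $K_{(s,t)}\circ G_t$ over $t$, gives
$$K=L_T+\sum_sE_s\circ K_{(s,T+1)},\qquad K_{(s,T+1)}=G_{s+1}+\sum_{t>s}K_{(s,t)}\circ F_t .$$
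Therefore
$$K-\tilde K=\sum_{s<t}E_s\circ K_{(s,t)}\circ F_t. \tag{4}$$
Each term contains two independent sketching errors.

**Three moment bounds.** Let $S,S'$ be independent sign matrices as above, and put $\Delta=I-S^\top S$ and $\Delta'=I-S'^\top S'$. Both have mean zero. For a fixed matrix $M$, expanding in the signs gives
$$\mathbb E\langle\Delta,M\rangle^2=\frac1R\sum_{p<q}(M_{pq}+M_{qp})^2\le\frac2R\|M\|_F^2. \tag{5}$$
So the covariance matrix of the entries of $\Delta$ has operator norm at most $2/R$. The covariance matrix of the entries of $\Delta\otimes\Delta'$ is, up to reordering, the Kronecker product of two such matrices. Hence
$$\mathbb E\langle\Delta\otimes\Delta',M\rangle^2\le\frac4{R^2}\|M\|_F^2. \tag{6}$$
Finally, $\|SU\|_F^2=\|U\|_F^2-\langle\Delta,UU^\top\rangle$. So (5) and Cauchy–Schwarz give, for fixed matrices $U,V$,
$$\mathbb E\,\|SU\|_F^2\|SV\|_F^2\le(1+2/R)\,\|U\|_F^2\|V\|_F^2. \tag{7}$$

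**One term of (4).** Fix $s<t$ and define
$$\Psi(i)=\big(\ell_{s-1}(i)\otimes\phi_s(i)\otimes\phi_t(i)\otimes g_{t+1}(i)\big)\Big(\bigotimes_{s<j<t}\phi_j(i)\Big)^{\!\top}.$$
With $U=\sum_iu_i\Psi(i)$ and $V=\sum_iv_i\Psi(i)$, we have
$$X_{st}:=u^\top(E_s\circ K_{(s,t)}\circ F_t)v=\langle\Delta_s\otimes\Delta'_t,\ UV^\top\rangle .$$
Here $\Delta_s,\Delta'_t$ are formed from $S_s,S'_t$. The matrices $U,V$ depend only on $S_1,\dots,S_{s-1}$ and $S'_{t+1},\dots,S'_T$. By (6),
$$\mathbb EX_{st}^2\le4R^{-2}\,\mathbb E\|U\|_F^2\|V\|_F^2 .$$

Now consider the tensor $\sum_iu_i\,e_1\otimes\phi_1(i)\otimes\dots\otimes\phi_T(i)\otimes e_1$, whose norm is $\|u\|_K$. Up to reshaping, $U$ arises from it by applying at most $T$ independent sketch matrices in turn, each to one pair of modes. The same operations produce $V$ from the corresponding tensor for $v$. Applying (7) at each step, and using $R\ge2T$, gives
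$$\mathbb E\|U\|_F^2\|V\|_F^2\le(1+2/R)^T\|u\|_K^2\|v\|_K^2\le e\,\|u\|_K^2\|v\|_K^2 .$$

**Summing.** Distinct terms $X_{st}$ and $X_{s't'}$ are orthogonal. If $s>s'$, then $X_{s't'}$ does not involve $S_s$, while $X_{st}$ has mean zero over $S_s$ with everything else fixed. If $s=s'$ and $t<t'$, the same argument applies to $S'_t$. Hence
$$\mathbb E\big(u^\top(K-\tilde K)v\big)^2\le\frac{T^2}2\cdot\frac{4e}{R^2}\,\|u\|_K^2\|v\|_K^2\le\delta^2\|u\|_K^2\|v\|_K^2 .\qquad∎$$

## 4. The solver

A standard iterative method needs about $\sqrt{n/\lambda}$ multiplications, which is too many if each has full accuracy. We instead recurse on $\lambda$, so that most multiplications use small sketches.

In this section $K$ is structured of order $n$, so $\operatorname{tr}K\le n$, and $A=K+\lambda I$ for any $\lambda>0$. A *$\tau$-solver for $\lambda$* is a randomized procedure $\mathcal S$ such that
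$$[\mathcal S(b)-A^{-1}b]_A\le\tau\|b\|_{A^{-1}}\qquad\text{for every }b.$$

**Lemma 6 (refinement).** Suppose $0<\delta\le1$ and $\theta:=\delta\sqrt{n/\lambda}\le1/5$. Using $m$ calls to a $\frac14$-solver for $\lambda$ and $m$ calls to $\mathrm{MV}_\delta$, one can compute $x$ with
$$[x-A^{-1}b]_A\le(2^{-m}+3\theta)\,\|b\|_{A^{-1}}, \tag{8}$$
$$[u^\top(b-Ax)]\le(2^{-m}+3\delta)\,\|u\|_A\|b\|_{A^{-1}}\quad\text{for every fixed }u. \tag{9}$$

*Proof.* Set $r_0=b$ and iterate
$$p_j=\mathcal S(r_j),\qquad r_{j+1}=r_j-\lambda p_j-\mathrm{MV}_\delta(p_j).$$
Output $x=\sum_{j<m}p_j$.

Let $f_j=\mathrm{MV}_\delta(p_j)-Kp_j$ and $B_j=[r_j]_{A^{-1}}$. The solver guarantee gives $[r_j-Ap_j]_{A^{-1}}\le B_j/4$ and $[p_j]_A\le5B_j/4$. Square (2) and sum it over the columns $u$ of $A^{-1/2}$. This gives
$$[f_j]_{A^{-1}}\le\delta\sqrt{\operatorname{tr}(KA^{-1})}\;[p_j]_A\le\theta\,[p_j]_A .$$
Thus $B_{j+1}\le B_j/4+5\theta B_j/4\le B_j/2$, and so $\sum_j[p_j]_A\le3B_0$.

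Finally, $b-Ax=r_m+\sum_{j<m}f_j$. Taking $A^{-1}$-norms gives (8). Pairing with $u$ and applying (2) to each $f_j$ gives (9). ∎

**Lemma 7 (lowering the regularization).** Let $\kappa\ge4$ and $\tau=1/(64\kappa^2)$. A $\frac14$-solver for $\lambda$ can be built from $O(\sqrt\kappa\log\kappa)$ calls to a $\tau$-solver $\mathcal S$ for $\kappa\lambda$, with $O(n)$ extra work per call.

*Proof.* Put $P=K+\kappa\lambda I$, $Q=(\kappa-1)\lambda P^{-1}$ and $\rho=1-\kappa^{-1/2}$. Starting from $x_{-1}=x_0=0$, iterate
$$x_{j+1}=(1+\rho^2)\,\mathcal S\big(b+(\kappa-1)\lambda x_j\big)-\rho^2x_{j-1}.$$
Assume $b\ne0$, and let $x^*=A^{-1}b$ and $z_j=x_j-x^*$. The exact answer to the $j$th call is $x^*+Qz_j$. Hence
$$z_{j+1}=2\rho Zz_j-\rho^2z_{j-1}+w_j,\qquad Z=\frac{1+\rho^2}{2\rho}\,Q,$$
where $[w_j]_P\le2\tau(\|x^*\|_P+[z_j]_P)$.

The spectrum of $Q$ lies in $[0,1-1/\kappa]$. Since $(1-\rho)^2=1/\kappa$, we have $(1+\rho^2)(1-1/\kappa)\le2\rho$, so the spectrum of $Z$ lies in $[0,1]$.

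Let $U_j$ be the Chebyshev polynomials of the second kind, with $U_{-1}=0$. By induction,
$$z_j=\rho^jU_j(Z)z_0-\rho^{j+1}U_{j-1}(Z)z_{-1}+\sum_{i=0}^{j-1}\rho^{j-1-i}U_{j-1-i}(Z)\,w_i .$$
The matrix $Z$ commutes with $P$, and $|U_j|\le j+1$ on $[0,1]$. Also $\sum_{j\ge0}(j+1)\rho^j=\kappa$. So $\zeta_j=[z_j]_P/\|x^*\|_P$ satisfies
$$\zeta_j\le(2j+1)\rho^j+2\tau\kappa\big(1+\max_{i<j}\zeta_i\big).$$
The first term is at most $2/(1-\rho)=2\sqrt\kappa$. By induction $\zeta_j\le3\sqrt\kappa$ for all $j$, and the second term is at most $8\tau\kappa^{3/2}=1/(8\sqrt\kappa)$.

For some $m=O(\sqrt\kappa\log\kappa)$, the first term is also at most $1/(8\sqrt\kappa)$. Since $A\preceq P\preceq\kappa A$,
$$[z_m]_A\le\frac{\|x^*\|_P}{4\sqrt\kappa}\le\frac{\|x^*\|_A}4=\frac{\|b\|_{A^{-1}}}4 .\qquad∎$$

**Proposition 8.** For $\lambda\le n$ there is a $\frac14$-solver that runs in time $\tilde O(\mathcal C(\sqrt{n/\lambda}))$.

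*Proof.* Let $\kappa$ be a constant chosen below, let $\tau=1/(64\kappa^2)$, and put $\lambda_j=\kappa^j\lambda$. Stop at the first $j$ with $\lambda_j\ge4n$. At that level the map $b\mapsto b/\lambda_j$ is a $\frac14$-solver, because its error is $(K/\lambda_j)(K+\lambda_jI)^{-1}b$ and $\|K\|\le n$.

Given a $\frac14$-solver for $\lambda_j$ with $j\ge1$, apply Lemma 6 with
$$\delta_j=(\tau/6)\sqrt{\lambda_j/n}\le1,\qquad m=\lceil\log_2(2/\tau)\rceil .$$
By (8) this gives a $\tau$-solver for $\lambda_j$. Lemma 7 then gives a $\frac14$-solver for $\lambda_{j-1}$. One call to it makes at most $C\sqrt\kappa\log^2\kappa$ calls to the level-$j$ solver and as many to $\mathrm{MV}_{\delta_j}$, for an absolute constant $C$.

Since $\beta>1$, we can choose $\kappa$ with $C\sqrt\kappa\log^2\kappa\le\kappa^{\beta/2}$. Then there are at most $\kappa^{j\beta/2}$ calls to $\mathrm{MV}_{\delta_j}$ in total. Because $1/\delta_j=O(\kappa^{-j/2}\sqrt{n/\lambda})$, each costs $\kappa^{-j\beta/2}\,\tilde O(\mathcal C(\sqrt{n/\lambda}))$. These calls dominate all other work, and there are $O(1+\log(n/\lambda))$ levels. ∎

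## 5. Proof of Theorem 1

**Structured kernels.** First suppose that the kernel matrix of all training and test points is structured. Put
$$\theta=\varepsilon/100,\qquad\delta=\theta\sqrt{\lambda/n},\qquad B=\|y\|_{A^{-1}}\le\|y\|/\sqrt\lambda .$$
Run Lemma 6 with $b=y$, $m=\lceil\log_2(1/\delta)\rceil$ and the solver of Proposition 8. Call the output $\hat\alpha$, and let $w=\hat\alpha-\alpha^*$. The time is $\tilde O(\mathcal C(1/\delta))$, as claimed.

For any training or test point $z$, the matrix $\begin{pmatrix}A&k_z\\k_z^\top&1\end{pmatrix}$ is PSD. Thus $u=A^{-1}k_z$ satisfies $\|u\|_A^2=k_z^\top A^{-1}k_z\le1$. By (8) and (9),
$$[w]_A\le4\theta B,\qquad[k_z^\top w]\le4\delta B. \tag{10}$$

For (a), pad $\hat\alpha$ with zeros and apply $\mathrm{MV}_\delta$ for the matrix of all points. Since $[\hat\alpha]_A\le2B$, the output at $z$ differs from $k_z^\top\hat\alpha$ by at most $2\delta B$ in root mean square. So it differs from $\mu(z)$ by at most $6\delta B$ in root mean square, and by more than $18\delta B$ with probability at most $1/9$.

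Take coordinatewise medians over $O(\log n)$ independent runs. With probability at least $1-n^{-10}$, all errors are then at most $18\delta B\le\frac\varepsilon2\|y\|/\sqrt n$.

For (b), we have $J(\alpha^*)=\lambda B^2$ and $J(\hat\alpha)-J(\alpha^*)=\|Kw\|^2+\lambda w^\top Kw$. By (10), the expectation of this difference is at most
$$16n\delta^2B^2+16\lambda\theta^2B^2=32\theta^2J(\alpha^*).$$
By Markov's inequality, with probability at least $0.98$ we have both $J(\hat\alpha)\le(1+\varepsilon^2/2)J(\alpha^*)$ and $\|w\|_A\le B$. The second bound implies $\|\hat\alpha\|\le2\|y\|/\lambda$.

**The true kernel.** Put $\Lambda=n+1/\lambda$ and $\eta=\varepsilon^2/(200\Lambda^6)$. Run the algorithm above on the structured approximation from Lemma 4, and mark its quantities with primes. Then $\|K-K'\|\le n\eta$, and so $\|A^{-1}-A'^{-1}\|\le n\eta/\lambda^2$. Hence
$$|\mu(z)-\mu'(z)|\le\Big(\frac{\sqrt n\,\eta}\lambda+\frac{n^{3/2}\eta}{\lambda^2}\Big)\|y\|\le\frac{2\Lambda^4\eta\,\|y\|}{\sqrt n},$$
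which proves (a).

For $\|\alpha\|\le2\|y\|/\lambda$, expanding the objective gives $|J(\alpha)-J'(\alpha)|\le16\Lambda^4\eta\|y\|^2$. Also $\min J\ge\lambda\|y\|^2/(n+\lambda)\ge\|y\|^2/(2\Lambda^2)$. So at both $\hat\alpha$ and $\alpha^*$, the two objectives differ by at most $0.16\,\varepsilon^2\min J$. Since $\min J'\le J'(\alpha^*)$,
$$\frac{J(\hat\alpha)}{\min J}\le(1+\varepsilon^2/2)(1+0.16\varepsilon^2)+0.16\varepsilon^2\le1+\varepsilon^2 .\qquad∎$$

## 6. Proof of Theorem 2

Normalize $\|v\|_1=1$ and pad $v$ with zeros. By Lemma 4, at a cost of $\varepsilon/2$ in error, we may assume that the matrix $K$ of all points is structured. Put $R=\varepsilon^{-2/(\beta+2)}$ and $m=\lceil R^\beta\rceil$.

Sample indices $i_1,\dots,i_m$ independently with probabilities $|v_i|$, and let
$$v'=\frac1m\sum_j\operatorname{sign}(v_{i_j})\,e_{i_j}.$$
Each sample has mean $v$ and $K$-norm at most $1$, so $[v-v']_K\le m^{-1/2}$. Output
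$$Kv'+\mathrm{MV}_{1/(6R)}(v-v').$$
The first term is computed directly in time $\tilde O(nm)$, so the total time is $\tilde O(\mathcal C(R))$. By (2), each coordinate has root-mean-square error at most $1/(6R\sqrt m)\le\varepsilon/6$. Medians over $O(\log n)$ runs make every error at most $\varepsilon/2$, with the stated probability.

For (a), take $(h,\beta)=(1,1.2501)$, so that $2\beta/(\beta+2)<0.77$. If $R\le n$, then $\mathcal C(R)\le2nR^\beta$. If $R>n$, direct evaluation already costs only $\tilde O(n^2)\le\tilde O(nR^\beta)$.

For (b), take $\beta$ close to $1$ and $c$ small enough that $R^h\le n$.

For (c), apply (a) with $\varepsilon/(2n)$ and use $\|v\|_1\le\sqrt n\|v\|_2$. ∎

## 7. Proof of Corollary 3

The means are given by Theorem 1(a). We reduce the other quantities to $n^{o(1)}$ calls to Theorem 1(a), each with accuracy $\varepsilon'=n^{-o(1)}$. With $(h,\beta)=(2,1.2502)$, each call costs $n^{1.6251+o(1)}$.

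All the quantities involved are Lipschitz in the entries of the PSD kernel matrix, with constant $\operatorname{poly}(n,1/\lambda)$. So by Lemma 4 we may assume that this matrix is structured. It suffices to obtain errors $O(\varepsilon)$ and $O(\varepsilon n)$.

**Variances.** We use the sampling identity of [PY10]. For a product matrix $K$, form the left sketch with $R=2T$, and put $f_i=\langle\chi,\ell_T(i)\rangle$ for a random sign vector $\chi$. This takes time $\tilde O(n)$. Then $\mathbb Eff^\top=\mathbb EL_T=K$, and (7) gives
$$\mathbb E(u^\top f)^4\le3\,\mathbb E\Big\|\sum_iu_i\ell_T(i)\Big\|^4\le3e\,\|u\|_K^4 .$$
For a convex combination with weights $w_j$, add independent such vectors with coefficients $\sqrt{w_j}$.

Let $y'$ be the training part of $f$ plus independent noise $\pm\sqrt\lambda$ in each coordinate. Put $W_z=f_z-k_z^\top A^{-1}y'$. Since $\mathbb Ey'y'^\top=A$, we have $\mathbb EW_z^2=\sigma^2(z)\le1$. Moreover $W_z$ is a sum of independent centered variables of kurtosis at most $3e$, so $\mathbb EW_z^4\le3e$. A median of means over $M=O(\varepsilon^{-2}\log n)$ samples of $W_z^2$ therefore gives every $\sigma^2(z)$ to error $\varepsilon$, with high probability.

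With probability at least $0.99$, all samples satisfy $\|y'\|^2\le100M(1+\lambda)n$. Theorem 1(a) with $\varepsilon'=\varepsilon/\sqrt{100M(1+\lambda)}$ then computes every $W_z$ to error $\varepsilon$. This changes the square root of each group mean by at most $\varepsilon$, and hence changes the median by $O(\varepsilon)$.

**Likelihood.** We need $y^\top A^{-1}y$ and $\log\det A$. The first equals $\big(\|y\|^2-\sum_iy_i\mu(x_i)\big)/\lambda$, so it follows from the means. For the second,
$$\log\det A=n\log\lambda+\int_\lambda^\infty d_t\,\frac{dt}t,\qquad d_t=\operatorname{tr}\big(K(K+tI)^{-1}\big).$$
The function $d_t$ is decreasing and at most $\min(n,n/t)$. Truncating the integral at $\max(\lambda,1/\varepsilon)$ and taking a Riemann sum with step $\varepsilon$ in $\log t$ costs error $O(\varepsilon n)$. This uses $n^{o(1)}$ nodes.

At each node we use Hutchinson's estimator $\chi^\top K(K+tI)^{-1}\chi$, for a random sign vector $\chi$. It has mean $d_t$ and variance at most $2n$, so with probability $1-o(1)$ all these estimates are within $n^{0.6}$ of their means. Each is the inner product of $\chi$ with the posterior means for labels $\chi$ and noise variance $t$. Theorem 1(a) computes it to error $\varepsilon'n$, which suffices for a small enough $\varepsilon'=n^{-o(1)}$. ∎

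## 8. Limitations

The running times are polynomial in $1/\varepsilon$, so they do not conflict with the high-accuracy hardness results of [BIS17, ACSS20]. The dependence on $d$ is polynomial rather than linear. The speedup relies on fast matrix multiplication, and I make no claim about practical performance or floating-point stability. Even with optimal matrix multiplication, this method stops at $n^{3/2}$ for regression and $n\varepsilon^{-2/3}$ for kernel sums. Whether those bounds can be beaten is open.
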